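\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\def\eps{\varepsilon}
\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\FF{{\mathbb F}}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\SL}{SL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{longEx}[thm]{Example}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{longRem}[thm]{Remark}

\title[Entropy and coarse embeddings]{Entropy and coarse embeddings into amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Property A is the coarse counterpart of amenability, and every group that embeds coarsely into an amenable group has it. We prove that the converse is false: there is a finitely presented group of finite asymptotic dimension that admits no coarse embedding, and not even a regular map, into any amenable group. The obstruction is the entropy of the images of random paths. We show that for a regular map from our group to an amenable group, the entropy per step would have to decrease by a fixed amount at arbitrarily many scales. This is impossible, because it is nonnegative and bounded above.
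\end{abstract}

\maketitle

\section{Introduction}

In~\cite{GMS}, Geller, Misiurewicz, and Sawicki attached to every metric space its \emph{coarse entropy}, which counts the paths that can be told apart at a large scale. This invariant is monotone under coarse embeddings, and it vanishes for a finitely generated group exactly when the growth is subexponential. Counting paths can therefore show that a space embeds coarsely into \emph{no} group of subexponential growth. The next natural class of targets is that of amenable groups. Here coarse entropy gives no information, since it is already infinite for the lamplighter group.

Which groups embed coarsely into amenable groups? A necessary condition is Yu's property A \cite{Yu}, which was modelled on amenability and is equivalent to exactness \cites{HR,Ozawa}. It is natural to ask whether this condition is also sufficient, that is, whether property A is precisely what coarse geometry can see of amenability. Amenable groups are indeed very accommodating. They may have infinite asymptotic dimension and zero Hilbert-space compression \cite{Austin}. Every hyperbolic group embeds quasi-isometrically into a finite product of binary trees \cite{BDS}, and hence into a product of lamplighter groups. To our knowledge, the failure of property A has been the only known reason for a finitely generated group not to embed coarsely into any amenable group.

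We answer the question in the negative. \emph{There is a finitely presented group of finite asymptotic dimension that does not embed coarsely into any amenable group} (Theorem~\ref{main} and Corollary~\ref{fp}). Recall that finite asymptotic dimension implies property A \cite{HR}. We use no lower bound on the distances in the image, so even injective Lipschitz maps are excluded. All groups in this paper are discrete.

The obstruction again comes from counting paths. A Lipschitz map between groups turns a random walk into a sequence of increments from a finite alphabet. The entropy per step of this sequence, measured in blocks of length $n$, can only decrease when blocks are merged. Hence it can decrease by a fixed amount only boundedly many times. Our group has infinitely many levels, and at each of them the walk moves inside a finite expander. We build a memory of bounded entropy that is updated reversibly by the increments and approximately locates the walk in that expander. If the target is amenable, then such a memory must contain information about the nearby increments, and this forces a decrease of entropy. Sufficiently distant levels force decreases at different scales.

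The closest earlier result that we know is due to Tucker-Drob \cite{TD}. He shows that for any \emph{countable} family of finitely generated groups, some finitely generated group embeds coarsely into none of them. His examples contain cubic graphs of unbounded girth, so by \cite{Willett} they do not have property~A. Like him, we combine counting with the graphical small cancellation theory of Gromov \cite{Gromov}, see also \cites{Ollivier,Gruber,Osajda}. Our counting step is the edge--vertex entropy inequality for random graphs \cites{Bowen,BS}. The concentration phenomenon that we derive from it is studied in much greater depth in \cite{ADTT}. We also borrow a commutator trick from Neumann and Neumann \cite{NN}. The way in which we play amenability against expansion was suggested by Wassermann's proof that the full $C^*$-algebra of a free group is not exact \cite{Wassermann}.

Section~\ref{sec:entropy} sets up the entropy of increments, and Section~\ref{sec:groups} contains background and two lemmata on finite graphs. The group is constructed in Section~\ref{sec:examples}. We prove the decrease of entropy in Section~\ref{sec:loss} and deduce the main results in Section~\ref{sec:nonemb}.

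\section{The entropy of a map along a random walk}\label{sec:entropy}

We will work with the following maps, introduced for graphs in \cite{BST}.

\begin{defi}
Let $\Gamma$ be a finitely generated group and let $A$ be any group. A map $f\colon\Gamma\to A$ is \emph{regular} if the cardinalities of its fibres are bounded and for every $s\in\Gamma$ the set $\{f(x)^{-1}f(xs): x\in\Gamma\}$ is finite.
\end{defi}

\begin{longRem}\label{injective}
If $A$ is countable and carries a proper left-invariant metric, then every coarse embedding $\Gamma\to A$ is regular. Indeed, the upper control function gives the finiteness condition, and the lower one bounds the diameters of fibres. If the fibres of a regular map have at most $m$ elements, then numbering the elements of each fibre gives an \emph{injective} regular map into $A\times\ZZ/m\ZZ$. This group is amenable whenever $A$ is.
\end{longRem}

For a subset $B$ of a group, $B^n$ is the set of products of $n$ elements of~$B$. We use amenability only through the following consequence of F{\o}lner's criterion: for every finite $B\subseteq A$ there is a nonempty finite $\Phi\subseteq A$ with $|\Phi B|\le 2|\Phi|$.

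Logarithms are natural, and all random variables take finitely many values. We write $H(\cdot)$ and $H(\cdot\mid\cdot)$ for Shannon entropy and conditional entropy, $I(\cdot\,;\cdot)$ for mutual information, and $H_2(a)$ for the entropy of the probability vector $(a,1-a)$.

\begin{defi}\label{blockEntropy}
Let $f\colon\Gamma\to A$ be regular and let $S\subseteq\Gamma$ be finite. Consider a random walk $x_t=x_0s_1\cdots s_t$, where $x_0,s_1,s_2,\dots$ are independent and each $s_t$ is uniform in~$S$. Its \emph{increments} are the pairs
\[X_t=(s_t,u_t),\qquad\text{where } u_t=f(x_{t-1})^{-1}f(x_t).\]
If $n$ divides $N$, we put
\[h_N(n)=\frac1N\sum_{i=1}^{N/n}H\big(X_{(i-1)n+1},\dots,X_{in}\big).\]
\end{defi}

The increments lie in a finite set $\mathcal A$ that depends only on $f$ and $S$. Consequently, whatever the distribution of $x_0$,
\begin{equation}\label{budget}
0\le h_N(n)\le\log|\mathcal A|.
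\end{equation}

The following lemma will give lower bounds for differences of such entropies. One should think of $Y_i$ as consecutive blocks of increments and of $\zeta_i$ as the states of a memory.

\begin{lem}\label{memory}
Let $Y_1,\dots,Y_k$ and $\zeta_0,\dots,\zeta_k$ be random variables. Assume that $\zeta_i$ is a function of $(\zeta_{i-1},Y_i)$ and that $\zeta_{i-1}$ is a function of $(\zeta_i,Y_i)$ for every $i$. Put $\Delta=\sum_iH(Y_i)-H(Y_1,\dots,Y_k)$. Then
\[\sum_{i=1}^k\big(I(\zeta_{i-1};Y_i)+I(\zeta_i;Y_i)\big)\le 2\Delta+H(\zeta_0)+H(\zeta_k).\]
\end{lem}

\begin{proof}
Since $\zeta_{i-1}$ is a function of $(\zeta_0,Y_1,\dots,Y_{i-1})$, the chain rule gives
\[\sum_iH(Y_i\mid\zeta_{i-1})\ge H(Y_1,\dots,Y_k\mid\zeta_0)\ge H(Y_1,\dots,Y_k)-H(\zeta_0).\]
Thus $\sum_iI(\zeta_{i-1};Y_i)\le\Delta+H(\zeta_0)$. Reversing the order of the indices gives $\sum_iI(\zeta_i;Y_i)\le\Delta+H(\zeta_k)$.
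\end{proof}

No independence is assumed here. In our application, $\zeta_0$ will depend on the future of the walk.

\section{Groups and graphs}\label{sec:groups}

We first collect the published results that we need. For the definitions of coarse embeddings, asymptotic dimension, and property A, see \cite{NY}.

\begin{thm}\label{asdim}
Asymptotic dimension has the following properties.
\begin{enumerate}[(i)]
\item\label{asdim1} The asymptotic dimension of a countable group is the supremum of those of its finitely generated subgroups. If $G'$ is a normal subgroup of a countable group $G$, then $\asdim G\le\asdim G'+\asdim G/G'$ \cite{DS}.
\item\label{asdim2} The asymptotic dimension of a torsion-free hyperbolic group equals its cohomological dimension \cites{BM,BL}.
\item\label{asdim3} Amalgamated products and HNN extensions of finitely generated groups of finite asymptotic dimension have finite asymptotic dimension \cite{BD}.
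\end{enumerate}
\end{thm}

In particular, countable locally finite groups have asymptotic dimension zero, and countable virtually free groups have asymptotic dimension at most one.

Consider a finite graph whose edges are oriented and labelled by letters from a finite alphabet $D_0$. The labelling is \emph{reduced} if no two edges with the same label have the same initial vertex or the same terminal vertex. The \emph{group defined by the graph} has generators $D_0$, and its relators are the words read along closed paths.

\begin{thm}[\cites{Gromov,Ollivier,Gruber}]\label{smallCancellation}
Assume that the labelling is reduced and that, for some $\lambda\in\NN$, all cycles are longer than $6\lambda$ and distinct non-backtracking paths of length $\lambda$ carry distinct words. Then the group defined by the graph is hyperbolic, torsion-free, and of cohomological dimension at most~$2$. Every label-preserving map from a component of the graph to the Cayley graph is injective.
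\end{thm}

Moreover, the words on simple cycles form a presentation with Dehn function at most $8n$ \cite{Gruber}. So the word problem is solvable uniformly in the graph.

By a \emph{$(K,M)$-graph} we mean a graph $W$ with at most $M$ vertices and all degrees at most $K$. Its path metric $d_W$ may take the value $\infty$. If $X$ and $D$ are subsets of a group, a map $\chi\colon X\to W$ is \emph{$D$-Lipschitz} when $d_W(\chi(x),\chi(xh))\le1$ for all $h\in D$ and $x\in X$ with $xh\in X$. We fix $\eps=1/144$.

The point of the next lemma is that $R$ does not depend on $M$.

\begin{lem}\label{concentration}
There is $d_0\in\NN$, and for every $K\in\NN$ there is $R=R(K)\in\NN$, with the following property. For every $M$ and all sufficiently large $N$ there are
\begin{itemize}
\item a torsion-free hyperbolic group $G$ of cohomological dimension at most~$2$,
\item a generating set $D_0$ of $G$ with at most $d_0$ elements, and
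\item a subset $\Theta\subseteq G$ with $N$ elements,
\end{itemize}
such that every $D_0$-Lipschitz map from $\Theta$ to a $(K,M)$-graph sends at least $(1-\eps)N$ points into a single ball of radius $R$.
\end{lem}

\begin{proof}
We may assume that $M\ge2$. Let $p_1,p_2$ be independent uniform permutations of $\Theta=\{1,\dots,N\}$. We regard functions on $\Theta$ as random variables with respect to the uniform measure.

\smallskip\noindent\emph{An entropy inequality.} With probability tending to $1$ as $N\to\infty$, every $\chi\colon\Theta\to\{1,\dots,M\}$ satisfies
\begin{equation}\label{edgeVertex}
H(\chi)\le H(\chi\circ p_1\mid\chi)+H(\chi\circ p_2\mid\chi)+N^{-1/2}.
\end{equation}
To see this, we use the standard estimates for the number of sequences with a given empirical distribution \cite[Chapter~2]{CK}. Prescribe distributions of $(\chi,\chi\circ p_1)$ and $(\chi,\chi\circ p_2)$ that violate \eqref{edgeVertex}, and denote the three entropies in \eqref{edgeVertex} by $e_0,e_1,e_2$. There are at most $\exp(N(e_0+e_1+e_2))$ triples $(\chi,\chi_1,\chi_2)$ for which the pairs $(\chi,\chi_i)$ have these distributions. For each of them, the event $\chi\circ p_i=\chi_i$ has probability at most $(N+1)^M\exp(-Ne_0)$. There are at most $(N+1)^{2M^2}$ choices of the distributions. So \eqref{edgeVertex} fails with probability at most $(N+1)^{2M^2+2M}\exp(-\sqrt N)$.

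\smallskip\noindent\emph{Girth.} Form the graph with an edge from $\theta$ to $p_i(\theta)$ for all $\theta$ and $i$, and put $\ell=\lfloor\frac14\log N\rfloor$. Follow a fixed nontrivial reduced word of length at most $\ell$ in $p_1^{\pm1},p_2^{\pm1}$ from a fixed vertex. Until a vertex is repeated, each step reveals a new value of a permutation. Thus the path is closed with probability at most $\ell^2/(N-\ell)$. The expected number of vertices on cycles of length at most $\ell$ is therefore at most $2\cdot3^\ell\ell^2N/(N-\ell)=o(\sqrt N)$.

Fix $p_1,p_2$ that satisfy \eqref{edgeVertex} and give at most $\sqrt N$ such vertices. Delete all edges at these vertices. From now on $\Theta$ denotes the resulting graph. Its cycles are longer than $\ell$, and for each $i$ at most $2\sqrt N$ of the $p_i$-edges have been deleted.

\smallskip\noindent\emph{Concentration.} Let $\chi$ be a map from $\Theta$ to a $(K,M)$-graph that sends adjacent vertices to equal or adjacent ones. By conditioning on whether an edge has been deleted, we get
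\[H(\chi\circ p_i\mid\chi)\le\log2+\log(K+1)+2N^{-1/2}\log M.\]
For large $N$, inequality \eqref{edgeVertex} yields $H(\chi)\le2\log(2K+2)+1$. Hence some fibre of $\chi$ has at least $aN$ elements, where $a=1/(12(K+1)^2)$.

Choose $\delta\in(0,1/6)$ with $3H_2(3\delta)<\min(H_2(a),H_2(\eps))$. For large $N$, every $X\subseteq\Theta$ with $aN\le|X|\le(1-\eps)N$ has more than $\delta N$ neighbours outside $X$. Otherwise $1_X\circ p_i$ and $1_X$ would differ in at most $2\delta N+2\sqrt N\le3\delta N$ points, and \eqref{edgeVertex} would give
\[\min(H_2(a),H_2(\eps))\le H(1_X)\le2H_2(3\delta)+N^{-1/2},\]
contrary to the choice of $\delta$. So for $R=\lceil1/\delta\rceil$ the $R$-neighbourhood of our fibre has at least $(1-\eps)N$ elements. Its image lies in a ball of radius~$R$.

\smallskip\noindent\emph{The group.} Let $k=\lceil16e^{122}\rceil$ and $\lambda=\lfloor\ell/7\rfloor$. For large $N$ we have $\lambda\ge\frac1{30}\log N$. Label each $p_i$-edge by a pair $(i,c)$, where the numbers $c\in\{1,\dots,k\}$ are uniform and independent. This labelling is reduced.

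Two distinct non-backtracking paths of length $\lambda$ can carry the same word only if they follow the same word in $p_1^{\pm1},p_2^{\pm1}$ from different vertices. There are at most $N^24^\lambda$ such pairs. In such a pair, neither path repeats an edge, and at each moment the two paths use different edges. The $\lambda$ required equalities of labels thus form a multigraph without loops and with degrees at most $2$, whose spanning forest has at least $\lambda/2$ edges. So they all hold with probability at most $k^{-\lambda/2}$. Since $N^24^\lambda k^{-\lambda/2}\le N^{2-61/30}<1$, some labelling satisfies the assumptions of Theorem~\ref{smallCancellation}.

Add one unused letter, so that the alphabet $D_0$ has $d_0=2k+1$ elements and the group $G$ defined by the graph is infinite. Embed the components of $\Theta$ in the Cayley graph, and make their images disjoint by left translations. This identifies $\Theta$ with the required subset of $G$.
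\end{proof}

Our expanders will be the classical ones. For the rest of the paper, let $F=\SL_2(\ZZ)$ and
\[S=\left\{1,\ \begin{pmatrix}1&\pm1\\0&1\end{pmatrix},\ \begin{pmatrix}1&0\\\pm1&1\end{pmatrix}\right\}.\]
For a prime $p$, let $Q=\SL_2(\FF_p)$ and let $\pi\colon F\to Q$ be the reduction, which is surjective. Define a self-adjoint operator $P$ on the real space $\ell^2(Q)$ by $P\psi(q)=\frac15\sum_{s\in S}\psi(q\pi(s))$. By Selberg's theorem (see \cite[Section~4.4]{Lubotzky}) and because $1\in S$, there is a rational $\beta\in(0,1)$, independent of $p$, that bounds the norm of $P$ on functions of mean zero. Hence
\begin{equation}\label{mixing}
\left|\langle\psi,P^n\psi'\rangle-\frac{(\sum\psi)(\sum\psi')}{|Q|}\right|\le\beta^n\|\psi\|\,\|\psi'\|.
\end{equation}
The \emph{density} of $X\subseteq Q$ is $|X|/|Q|$.

For a Lipschitz map $\varphi$ from $Q$ to a group, the elements $\varphi(q)^{-1}\varphi(q')$ with $q'$ near $q$ take few values. We will now see that if $\varphi$ is injective, then the products in the opposite order take many values.

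\begin{defi}\label{rareDefi}
Fix $r\in\NN$, $\eta\in(0,1)$, and a map $\varphi$ from $Q$ to a group. A pair $(q,q')$ is \emph{close} if $q'\in q\pi(S)^r$, and its \emph{quotient} is $\varphi(q)\varphi(q')^{-1}$. A close pair is \emph{rare} if at most $\eta|Q|$ close pairs have the same quotient.
\end{defi}

\begin{lem}\label{rare}
Let $\alpha,\eta\in(0,1)$ and $K\in\NN$, and let $r\in\NN$ be even with $\beta^r<\alpha/2$. The following holds for all sufficiently large $p$. Let $A$ be any group, let $B\subseteq A$ be symmetric with $1\in B$ and $|B|\le K$, and let $\varphi\colon Q\to A$ be an injective map with $\varphi(q)^{-1}\varphi(q\pi(s))\in B$ for all $q\in Q$ and $s\in S$. Then every $X\subseteq Q$ of density at least $\alpha$ contains both entries of some rare pair.
\end{lem}

\begin{proof}
Suppose that $X$ is a counterexample. We will show that a random walk confined to $X$ has only polynomially many possible endpoints, which is incompatible with expansion. All constants below depend only on $\alpha,\eta,K$, and $r$.

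Let $\Lambda$ be the set of quotients of close pairs that are not rare. It is symmetric, contains $1$, and has at most $m=\lceil5^r/\eta\rceil$ elements. If $\lambda\in\Lambda$ is the quotient of a close pair $(q,q')$, then
\[\varphi(q)^{-1}\lambda\varphi(q)=\varphi(q')^{-1}\varphi(q)\in B^r.\]
By injectivity, $q$ and $\lambda$ determine $q'$, so the set $X_\lambda$ of such $q$ has density at least $\eta$. By \eqref{mixing}, the complement of $X_\lambda\pi(S)^{r'}$ has density at most $\beta^{2r'}/\eta$. Choose $r'$ with $m\beta^{2r'}/\eta\le\alpha/2$. Then there is $X'\subseteq X$ of density at least $\alpha/2$ such that
\[\varphi(q)^{-1}\lambda\varphi(q)\in B^{r+2r'}\qquad\text{for all }q\in X',\ \lambda\in\Lambda.\]
So the tuple $(\varphi(q)^{-1}\lambda\varphi(q))_{\lambda\in\Lambda}$ takes at most $J=K^{(r+2r')m}$ values on $X'$. If it takes the same value at $q$ and $q'$, then $\varphi(q)\varphi(q')^{-1}$ commutes with~$\Lambda$.

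Let $Z$ be the centre of $\langle\Lambda\rangle$. Consider $q_0,\dots,q_k\in X'$ such that consecutive points form close pairs, and put $a_i=\varphi(q_i)\varphi(q_0)^{-1}$. We have $a_ia_{i-1}^{-1}\in\Lambda$, because $X$ contains no rare pair. By the previous paragraph, the $a_i$ have at most $J$ distinct images in $\langle\Lambda\rangle/Z$. These images form a connected subset of the Cayley graph and include the identity. Hence $a_i=z_iw_i$ with $z_i\in Z$, $w_i\in\Lambda^J$, and $z_0=w_0=1$. Now
\[z_iz_{i-1}^{-1}=a_ia_{i-1}^{-1}w_{i-1}w_i^{-1}\in Z\cap\Lambda^{2J+1},\]
and this set consists of at most $J'=m^{2J+1}$ commuting elements. It follows that $a_k$ has at most $J'(k+1)^{J'}$ possible values. By injectivity, the same bound holds for $q_k$ when $q_0$ is given.

Now let $q_0,q_1,\dots$ be the Markov chain with operator $P^r$, started from the uniform distribution on $Q$. Let $\Pi$ be multiplication by $1_{X'}$. As $r$ is even, $\Pi P^r\Pi$ is positive semidefinite, and $\langle1_{X'},P^r1_{X'}\rangle\ge|X'|^2/|Q|$. Jensen's inequality for the spectral measure gives
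\[\PP(q_0,\dots,q_k\in X')=\frac{\langle1_{X'},(\Pi P^r\Pi)^k1_{X'}\rangle}{|Q|}\ge\left(\frac{|X'|}{|Q|}\right)^{k+1}.\]
By \eqref{mixing}, every entry of $P^{rk}$ is at most $\beta^{rk}+1/|Q|$. We conclude that
\[(\alpha/2)^{k+1}\le J'(k+1)^{J'}\big(\beta^{rk}+1/|Q|\big).\]
Since $\beta^r<\alpha/2$, this is false if we choose first $k$ and then $p$ large enough.
\end{proof}

\section{Examples}\label{sec:examples}

The construction has two parts. We first move the concentration of Lemma~\ref{concentration} from the set $\Theta$ to the cosets of a prescribed finite group. We then assemble infinitely many of the resulting groups into one.

\subsection{Concentration on cosets of finite subgroups}

For a finite group $L$ and a group $G$, the wreath product $L\wr G$ is $V\rtimes G$. Here the \emph{base group} $V$ consists of the finitely supported functions $c\colon G\to L$, and $(gcg^{-1})(x)=c(g^{-1}x)$. We identify $L$ with the functions supported at the identity.

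\begin{prop}\label{cosets}
There is $d\in\NN$, and for every $K\in\NN$ there is $C=C(K)\in\NN$, with the following property. For every finite group $Q$ and every $M\in\NN$ there are
\begin{itemize}
\item a group $E=L\wr G$, where $L$ is a finite group containing $Q$, and $G$ is torsion-free hyperbolic of cohomological dimension at most~$2$,
\item a subset $D\subseteq E$ with at most $d$ elements, and
\item a nonempty finite subset $\Omega\subseteq E$ with $\Omega Q=\Omega$,
\end{itemize}
such that every $D$-Lipschitz map $\chi$ from $E$ to a $(K,M)$-graph $W$ satisfies
\[\PP\big(d_W(\chi(\omega),\chi(\omega q))>C\big)\le\tfrac1{16}\]
for $(\omega,q)$ uniform in $\Omega\times Q$.
\end{prop}

\begin{proof}
Let $L=Q\wr\ZZ/|Q|\ZZ$, and let $\rho\in L$ be the standard generator of the cyclic factor. Embed $Q$ in $L$ as the constant functions. For $q\in Q$, let $a_q\in L$ be the function $i\mapsto q^i$. Then, as in \cite{NN},
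\begin{equation}\label{commutator}
a_q\rho a_q^{-1}\rho^{-1}=q.
\end{equation}

Take $R$, $G$, $D_0$, and $\Theta$ from Lemma~\ref{concentration}, with $N\ge|Q|/\eps^2$. Let $\theta,\theta'$ be independent and uniform in $\Theta$. There is a function $v\colon\Theta^{-1}\Theta\to Q$ such that the distribution of $(\theta,v(\theta'^{-1}\theta))$ is within $\eps$ of the uniform distribution on $\Theta\times Q$ in total variation. Indeed, for fixed $\theta$ the $N$ elements $\theta'^{-1}\theta$ are distinct. So for a uniformly random $v$ the expected distance is at most $\sqrt{|Q|/N}$ by the Cauchy--Schwarz inequality.

Define an element $b$ of the base group of $E=L\wr G$ by $b(g)=a_{v(g)}$ for $g\in\Theta^{-1}\Theta$ and $b(g)=1$ otherwise. Let $V_0$ be the finite group of functions supported in $\Theta\Theta^{-1}\Theta$, and put
\[D=D_0\cup\{b,\rho\},\qquad\Omega=V_0\Theta,\qquad d=d_0+2,\qquad C=8R+4.\]
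The conjugates of $b$ and of $L$ by elements of $\Theta$ lie in $V_0$. In particular, $\Omega Q=\Omega$.

Let $(c,\theta,\theta')$ be uniform in $V_0\times\Theta\times\Theta$, and put $\omega=c\theta$, $g=\theta^{-1}\theta'$, and $q=v(g^{-1})$. The commutator of $gbg^{-1}$ with $\rho$ is supported at the identity. By \eqref{commutator}, it is
\[g\,b\,g^{-1}\,\rho\,g\,b^{-1}\,g^{-1}\,\rho^{-1}=q.\]
Multiplying $\omega$ on the right by these eight factors in turn, we visit the points
\[c\theta,\ c\theta',\ c_1\theta',\ c_1\theta,\ c_2\theta,\ c_2\theta',\ c_3\theta',\ c_3\theta,\ c_4\theta=\omega q.\]
Put $c_0=c$. Each $c_i$ is the product of $c$ and an element of $V_0$ that depends only on $(\theta,\theta')$. Hence each triple $(c_i,\theta,\theta')$ is uniform. For every fixed $c'\in V_0$, the map $x\mapsto\chi(c'x)$ is $D_0$-Lipschitz on $\Theta$. Lemma~\ref{concentration} therefore gives
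\[\PP\big(d_W(\chi(c_i\theta),\chi(c_i\theta'))>2R\big)\le2\eps\qquad\text{for }i=0,1,2,3.\]
The other four moves are by $b^{\pm1}$ and $\rho^{\pm1}$, and each moves the value of $\chi$ by at most $1$. So $d_W(\chi(\omega),\chi(\omega q))>C$ with probability at most $8\eps$. The distribution of $(\omega,q)$ is within $\eps$ of uniform, and $9\eps=1/16$.
\end{proof}

\subsection{A group of finite asymptotic dimension}

The order of the choices below matters. It is possible because $d$ is absolute and $C(K)$ depends on neither $Q$ nor $M$.

\begin{longEx}\label{theGroup}
We define finitely generated groups $\Gamma_j=N_j\times F$ and finite sets $\Omega_j\subseteq N_j$ by induction, starting with the trivial group $N_0$ and $\Gamma_0=F$. Put $O_1=S$. For $j\ge2$, let $O_j$ be the union of the product set $\Omega_{j-1}\cdots\Omega_1$ and a finite generating set of $\Gamma_{j-1}$. At level $j\ge1$ we make the following choices.
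\begin{enumerate}[(a)]
\item Put $m_j=|O_j|+d+10$, $\ell_j=4(m_1+\dots+m_j)+4$, and $K_j=(j+1)^{\ell_j}$.
\item Put $C_j=C(K_j^2)$ and $\alpha_j=\frac18(K_j^2+1)^{-2C_j}$. Choose an even $r_j\in\NN$ with $\beta^{r_j}<\alpha_j/2$, and put $\eta_j=1/(jK_j^{r_j+2})$.
\item\label{choiceQ} Let $Q_j=\SL_2(\FF_p)$, where $p$ is so large that Lemma~\ref{rare} holds for $\alpha_j,\eta_j,K_j,r_j$. Let $\pi_j\colon F\to Q_j$ be the reduction.
\item\label{choiceT} Choose a multiple $T_j$ of $j!$ such that
\[\log\Big(|Q_j|\big(K_j^{2|Q_j|}+1\big)^{|Q_j|^2}\Big)\le T_j/j.\]
\item\label{choiceE} Apply Proposition~\ref{cosets} with $K=K_j^2$, $Q=Q_j$, and $M=K_j^{T_j}$. This gives a wreath product $E_j=V_j\rtimes G_j$ with $Q_j\le V_j$, and subsets $D_j,\Omega_j\subseteq E_j$.
\end{enumerate}
Now let
\[N_j=(V_1\times\dots\times V_j)\rtimes(G_1*\dots*G_j),\]
where $G_i$ acts on $V_i$ as in $E_i$ and trivially on the other factors. Thus $N_j$ contains $N_{j-1}$ and $E_j$, and $Q_i$ commutes with $E_{i'}$ for $i\ne i'$. Since $Q_j$ commutes with $N_{j-1}$, the formula
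\[(x,g)\mapsto(x\pi_j(g),g)\]
defines an injective homomorphism $\Gamma_{j-1}\to\Gamma_j$. Let $\Gamma_\infty$ be the direct limit. Denote by $\tau_j\colon F\to\Gamma_\infty$ the inclusion of the second factor of $\Gamma_j$. Then $\tau_j(F)$ commutes with $N_j$, and
\begin{equation}\label{diagonal}
\tau_0(g)=\pi_1(g)\cdots\pi_j(g)\tau_j(g).
\end{equation}

The set
\[D_j^+=O_j\cup D_j\cup\pi_j(S)\cup\tau_j(S)\]
has at most $m_j$ elements, and these sets together generate $\Gamma_\infty$. List their elements as $\gamma_1,\gamma_2,\dots$, using the first $m_1$ places for $D_1^+$, the next $m_2$ places for $D_2^+$, and so on, with repetitions if needed. Put $\gamma_i=1$ for $i\le0$.

Let $F_\infty$ be the free group on letters $\mathsf x_i$, $i\in\ZZ$. The assignments
\[\mathsf a\colon\mathsf x_i\mapsto\mathsf x_{i+1},\qquad\mathsf b\colon\mathsf x_i\mapsto\gamma_i\mathsf x_i\]
define automorphisms of $\Gamma_\infty*F_\infty$ that fix $\Gamma_\infty$ pointwise. They give an action of the free group $F(\mathsf a,\mathsf b)$, and we put
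\[\Gamma=(\Gamma_\infty*F_\infty)\rtimes F(\mathsf a,\mathsf b).\]
\end{longEx}

\begin{claim}
The group $\Gamma$ is generated by $\mathsf a,\mathsf b,\mathsf x_0$, and every element of $D_j^+$ has length at most $\ell_j$ in these generators. Moreover, $\asdim\Gamma\le5$, and the choices can be made so that $\Gamma$ is recursively presented.
\end{claim}

\begin{proof}
We have $\mathsf x_i=\mathsf a^i\mathsf x_0\mathsf a^{-i}$ and $\gamma_i=\mathsf b\mathsf x_i\mathsf b^{-1}\mathsf x_i^{-1}$. So the three elements generate $\Gamma$, and $\gamma_i$ has length at most $4i+4$ for $i\ge1$. This proves the first sentence.

The group $G_1*\dots*G_j$ is torsion-free hyperbolic of cohomological dimension at most $2$. The groups $V_i$ are locally finite, and $F$ is virtually free. Items \ref{asdim1} and \ref{asdim2} of Theorem~\ref{asdim} give $\asdim\Gamma_j\le3$ for all $j$, and hence $\asdim\Gamma_\infty\le3$. The retraction $\Gamma_\infty*F_\infty\to\Gamma_\infty$ has a free kernel. Two more applications of item~\ref{asdim1} give $\asdim\Gamma\le5$.

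Finally, the proofs above provide computable values for $C(K)$ and for the threshold in Lemma~\ref{rare}. The data in \ref{choiceE} consist of a labelled graph, its placement in $G_j$, and a function $v$. They can be found by exhaustive search. Indeed, there are finitely many $(K,M)$-graphs and finitely many maps from $\Theta$ into them, and the word problem in $G_j$ is solvable uniformly in the graph. The latter fact also lets us enumerate defining relations of the wreath products $E_j$. So we can enumerate generators and defining relations of $\Gamma_\infty$, and then of $\Gamma$. As $\Gamma$ is finitely generated, it is recursively presented.
\end{proof}

\section{Theorems}\label{sec:theorems}

\subsection{Decrease of entropy}\label{sec:loss}

We begin with a single block of increments. The next lemma shows that, in the presence of a F{\o}lner set, a memory that locates the walk in $Q$ both before and after the block must be correlated with that block.

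\begin{lem}\label{oneBlock}
Let a group $A$ act on a set $\Psi$ on the right. Let $B_*,\Phi\subseteq A$ be nonempty finite sets with $|\Phi B_*|\le2|\Phi|$. Let $n\in\NN$ and $Q=\SL_2(\FF_p)$. Suppose that to every $z\in\Psi$ there is assigned a set $\Sigma(z)\subseteq Q$ of density at most $\beta^n/(4|\Phi|)$. Call $(z,q)\in\Psi\times Q$ \emph{correct} if $q\in\Sigma(z)$.

Let $Y$ be a random variable, and let $U\in B_*$ and $\sigma\in Q$ be functions of~$Y$. Assume that $\sigma$ is distributed as the image in $Q$ of a product of $n$ independent uniform elements of $S$. Let $\zeta=(z,q)$ be a random element of $\Psi\times Q$, and put $\zeta'=(zU,q\sigma)$. If each of $\zeta$ and $\zeta'$ is correct with probability at least $3/4$, then
\[I(\zeta;Y)+I(\zeta';Y)\ge n\log(1/\beta)-4.\]
\end{lem}

\begin{proof}
Let $\mu,\mu',\nu$ be the distributions of $\zeta,\zeta',Y$. Let $\xi$ and $\xi'$ be equal to $\sqrt\mu$ and $\sqrt{\mu'}$ on correct pairs and to $0$ elsewhere. We will estimate from both sides the number
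\[\mathcal S=\sum_y\nu(y)\sum_{z,q}\xi(z,q)\,\xi'\big(zU(y),q\sigma(y)\big).\]

\smallskip\noindent\emph{Upper bound.} For $z\in\Psi$, define nonnegative functions $\psi_z,\psi'_z$ on $Q$ by
\[\psi_z(q)^2=\sum_{a\in\Phi}\xi(za,q)^2,\qquad\psi'_z(q)^2=\sum_{a\in\Phi B_*}\xi'(za,q)^2.\]
Their supports have densities at most $\beta^n/4$ and $\beta^n/2$. So \eqref{mixing} and the Cauchy--Schwarz inequality give
\[\langle\psi_z,P^n\psi'_z\rangle\le\big(1+8^{-1/2}\big)\beta^n\|\psi_z\|\,\|\psi'_z\|.\]
Also, $\sum_z\|\psi_z\|^2\le|\Phi|$ and $\sum_z\|\psi'_z\|^2\le2|\Phi|$. Substitute $za$ for $z$ in the definition of $\mathcal S$, sum over $a\in\Phi$, and apply the Cauchy--Schwarz inequality first in $a$ and then in $z$. We obtain
\begin{align*}
|\Phi|\,\mathcal S&\le\sum_z\sum_y\nu(y)\sum_q\psi_z(q)\,\psi'_z(q\sigma(y))\\
&=\sum_z\langle\psi_z,P^n\psi'_z\rangle\le\sqrt2\big(1+8^{-1/2}\big)\beta^n|\Phi|.
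\end{align*}
Thus $\mathcal S\le2\beta^n$.

\smallskip\noindent\emph{Lower bound.} Let $\varpi$ be the distribution of $(\zeta,Y)$, and consider the random variables
\[\iota=\log\frac{\varpi(\zeta,Y)}{\mu(\zeta)\nu(Y)},\qquad\iota'=\log\frac{\varpi(\zeta,Y)}{\mu'(\zeta')\nu(Y)}.\]
For a fixed value of $Y$, the map $\zeta\mapsto\zeta'$ is a bijection. Hence $\EE\iota=I(\zeta;Y)$ and $\EE\iota'=I(\zeta';Y)$, and both $\EE e^{-\iota}$ and $\EE e^{-\iota'}$ are at most $1$. Put $\mathcal I=I(\zeta;Y)+I(\zeta';Y)$. Let $\mathcal G$ be the event that both $\zeta$ and $\zeta'$ are correct, so that $\PP(\mathcal G)\ge1/2$. Using $-x\le e^{-x}$ on the complement of $\mathcal G$, we get $\EE[(\iota+\iota')1_{\mathcal G}]\le\mathcal I+2$. By Jensen's inequality,
\[\mathcal S\ge\EE\big[e^{-(\iota+\iota')/2}1_{\mathcal G}\big]\ge\PP(\mathcal G)\exp\left(-\frac{\mathcal I+2}{2\PP(\mathcal G)}\right)\ge\tfrac12e^{-\mathcal I-2}.\]
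The two bounds give $\mathcal I\ge n\log(1/\beta)-2-\log4$.
\end{proof}

From now on, $\Gamma$ is the group from Example~\ref{theGroup}. Let $\omega_1,\omega_2,\dots$ and $s_1,s_2,\dots$ be independent, with $\omega_i$ uniform in $\Omega_i$ and $s_t$ uniform in $S$. Put $g_t=s_1\cdots s_t$. By the \emph{$m$-th walk} we mean
\[x_t=\omega_m\omega_{m-1}\cdots\omega_1\,\tau_0(g_t).\]
After identifying $S$ with $\tau_0(S)$, this is a walk as in Definition~\ref{blockEntropy}. Only its starting point depends on $m$. Put $\kappa=\frac14\log(1/\beta)>0$.

\begin{thm}\label{decrease}
Suppose that $f$ is an injective regular map from $\Gamma$ to an amenable group $A$. For every integer $n\ge4/\kappa$ there is $j$ such that $n$ divides $T_j$ and the following holds. For every $m\ge j$ and every multiple $N$ of $T_j$, the $m$-th walk satisfies
\[h_N(n)-h_N(T_j)\ge\kappa.\]
\end{thm}

\begin{proof}
Let $B$ be the set of all $f(x)^{-1}f(xs)$ with $x\in\Gamma$ and $s\in\{1,\mathsf a^{\pm1},\mathsf b^{\pm1},\mathsf x_0^{\pm1}\}$. It is finite, symmetric, and contains $1$. Put $B_i=B^{\ell_i}$. By the claim following Example~\ref{theGroup},
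\begin{equation}\label{short}
f(x)^{-1}f(x\gamma)\in B_i\qquad\text{for all }x\in\Gamma,\ \gamma\in D_i^+.
\end{equation}
In particular, $u_t\in B_1$ for all $t$. By amenability, choose a nonempty finite $\Phi\subseteq A$ with $|\Phi B_1^n|\le2|\Phi|$. Then fix an integer
\[j\ge\max\big(n,\ |B|,\ 2/\kappa,\ 4|\Phi|\beta^{-n}\big).\]
Thus $n$ divides $T_j$, and $|B_j|\le K_j$. We omit the index $j$ from $Q$, $\pi$, $\tau$, $E$, $D$, $\Omega$, $K$, $C$, $T$, $\alpha$, $r$, and $\eta$.

Fix $m\ge j$ and $t_0\ge0$, and put $t_1=t_0+T$ and $k=T/n$. Split the increments $X_{t_0+1},\dots,X_{t_1}$ into consecutive blocks $Y_1,\dots,Y_k$ of length $n$. It suffices to prove that
\begin{equation}\label{goal}
\Delta=\sum_iH(Y_i)-H(Y_1,\dots,Y_k)\ge\kappa T,
\end{equation}
since we can then sum over $t_0=0,T,\dots,N-T$ and divide by $N$. Below, $t$ ranges over the integers in $[t_0,t_1]$.

\smallskip\noindent\emph{The walk at level $j$.} Since $\Omega Q=\Omega$, we may realise $\omega_j$ as $\omega q_0$, where $(\omega,q_0)$ is uniform in $\Omega\times Q$ and independent of the other variables. Put
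\begin{align*}
y&=\omega_m\cdots\omega_{j+1},\qquad q_t=q_0\pi(g_t),\\
w_t&=\omega_{j-1}\pi_{j-1}(g_t)\cdots\omega_1\pi_1(g_t).
\end{align*}
By \eqref{diagonal} and the commutation relations in Example~\ref{theGroup},
\[x_t=y\,\tau(g_t)\,\omega\,q_t\,w_t,\qquad w_t\in\Omega_{j-1}\cdots\Omega_1\subseteq D_j^+.\]
Define injective maps $\varphi_t\colon Q\to A$ by $\varphi_t(q)=f(y\tau(g_t)\omega q)$. By \eqref{short},
\begin{equation}\label{near}
f(x_t)^{-1}\varphi_t(q_t)\in B_j\qquad\text{and}\qquad\varphi_t(q)^{-1}\varphi_t(q\pi(s))\in B_j
\end{equation}
for all $q\in Q$ and $s\in S$. Write $\varphi=\varphi_{t_0}$. The words \emph{close} and \emph{rare} will refer to Definition~\ref{rareDefi} for $r$, $\eta$, and $\varphi$. By \ref{choiceQ}, Lemma~\ref{rare} applies to~$\varphi$.

To compare different times, define $\chi_t\colon E\to A$ by
\[\chi_t(e)=f\big(y\tau(g_{t_0})e\big)^{-1}f\big(y\tau(g_t)e\big).\]
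As $\tau(F)$ commutes with $E$, the second argument of $f$ is obtained from the first by at most $T$ right multiplications by elements of $\tau(S)$. So $\chi_t$ takes values in $W=B_j^T$. Join distinct $a,a'\in W$ by an edge when $a'\in B_jaB_j$. Then $W$ is a $(K^2,K^T)$-graph, and $\chi_t$ is $D$-Lipschitz by \eqref{short}. Since $\varphi_t(q)=\varphi(q)\chi_t(\omega q)$, we have
\begin{equation}\label{persist}
\chi_t(\omega q)=\chi_t(\omega q')\quad\Longrightarrow\quad\varphi_t(q)\varphi_t(q')^{-1}=\varphi(q)\varphi(q')^{-1}.
\end{equation}

\smallskip\noindent\emph{The memory.} Let $\Psi$ be the set of partial functions from $Q\times Q$ to $A$ that take each value at most $\eta|Q|$ times. The group $A$ acts on $\Psi$ on the right by $(za)(q,q')=a^{-1}z(q,q')a$. For $z\in\Psi$, put
\[\Sigma(z)=\{q\in Q: z(q,q')\text{ is defined and lies in }B_j^{r+2}\text{ for some }q'\}.\]
The density of $\Sigma(z)$ is at most $K^{r+2}\eta=1/j\le\beta^n/(4|\Phi|)$.

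Let $\mathcal R$ be the set of rare pairs $(q,q')$ with $\chi_{t_1}(\omega q)=\chi_{t_1}(\omega q')$. Define $z_t$ on $\mathcal R$ by
\[z_t(q,q')=f(x_t)^{-1}\,\varphi(q)\varphi(q')^{-1}\,f(x_t).\]
The pairs in $\mathcal R$ are rare, so $z_t\in\Psi$. Neither $\mathcal R$ nor $\varphi$ depends on $t$. Therefore
\begin{equation}\label{update}
(z_t,q_t)=\big(z_{t-1}u_t,\ q_{t-1}\pi(s_t)\big)\qquad\text{for }t_0<t\le t_1.
\end{equation}

Let $t\in\{t_0,t_1\}$. On $\mathcal R$ we may then replace $\varphi$ by $\varphi_t$ in the formula for $z_t$: this is trivial for $t_0$ and follows from \eqref{persist} for $t_1$. By \eqref{near}, $f(x_t)^{-1}\varphi_t(q)\in B_j^{|Q|}$ for all $q\in Q$. Hence $z_t$ takes values in $B_j^{2|Q|}$. Counting such partial functions and using \ref{choiceT}, we get
\begin{equation}\label{ends}
H(z_t,q_t)\le T/j\qquad\text{for }t\in\{t_0,t_1\}.
\end{equation}

\smallskip\noindent\emph{The memory locates the walk.} We claim that for every $t$
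\begin{equation}\label{locates}
\PP\big(q_t\in\Sigma(z_t)\big)\ge3/4.
\end{equation}
Condition on $y$ and $s_1,\dots,s_{t_1}$. The maps $\chi_t$ and $\chi_{t_1}$ are then fixed, while $(\omega,q_t)$ is uniform in $\Omega\times Q$. By \ref{choiceE} and Proposition~\ref{cosets}, with probability at least $7/8$ we have both
\begin{equation}\label{fewColours}
d_W\big(\chi_t(\omega),\chi_t(\omega q_t)\big)\le C\quad\text{and}\quad d_W\big(\chi_{t_1}(\omega),\chi_{t_1}(\omega q_t)\big)\le C.
\end{equation}

Now condition on $\omega$ as well. This fixes $\varphi$ and leaves $q_t$ uniform. Give $q\in Q$ the colour $(\chi_t(\omega q),\chi_{t_1}(\omega q))$. Call $q$ \emph{unmatched} if there is no rare pair $(q,q')$ whose entries have the same colour. By Lemma~\ref{rare}, the unmatched points of any one colour have density less than $\alpha$. At most $(K^2+1)^{2C}=1/(8\alpha)$ colours of $q_t$ are compatible with \eqref{fewColours}. So the probability that \eqref{fewColours} holds and $q_t$ is unmatched is at most $1/8$. Altogether, $q_t$ is unmatched with probability at most $1/4$.

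If $q_t$ is not unmatched, pick a rare pair $(q_t,q')$ whose entries have the same colour. This pair belongs to $\mathcal R$. By \eqref{persist} and \eqref{near},
\[z_t(q_t,q')=\big(f(x_t)^{-1}\varphi_t(q_t)\big)\big(\varphi_t(q')^{-1}f(x_t)\big)\in B_j\cdot B_j^{r+1}.\]
Thus $q_t\in\Sigma(z_t)$, which proves \eqref{locates}.

\smallskip\noindent\emph{Conclusion.} Put $\zeta_i=(z_{t_0+in},q_{t_0+in})$ for $0\le i\le k$. By \eqref{update} and \eqref{locates}, Lemma~\ref{oneBlock} applies to $\zeta_{i-1}$, $\zeta_i$, and $Y_i$. Here $B_*=B_1^n$, and $U$ and $\sigma$ are the products of the elements $u_t$ and $\pi(s_t)$ over the $i$-th block. Hence
\[I(\zeta_{i-1};Y_i)+I(\zeta_i;Y_i)\ge4\kappa n-4.\]
The update \eqref{update} is reversible, so Lemma~\ref{memory} and \eqref{ends} give
\[k(4\kappa n-4)\le2\Delta+2T/j.\]
Therefore $\Delta/T\ge2\kappa-2/n-1/j\ge\kappa$, which is \eqref{goal}.
\end{proof}

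\subsection{Non-embeddability}\label{sec:nonemb}

The same walk can be used at any finite number of levels, so the decreases add up.

\begin{thm}\label{main}
The group $\Gamma$ from Example~\ref{theGroup} has three generators and asymptotic dimension at most $5$, and it admits no regular map into any amenable group. In particular, $\Gamma$ has property A but does not embed coarsely into any amenable group.
\end{thm}

\begin{proof}
The statements about generators and dimension were proved in Section~\ref{sec:examples}, and property A follows by \cite{HR}. By Remark~\ref{injective}, it remains to exclude an injective regular map $f$ from $\Gamma$ to an amenable group.

Suppose that $f$ exists. The alphabet $\mathcal A$ in \eqref{budget} is the same for all of our walks. Choose an integer $l$ with $l\kappa>\log|\mathcal A|$ and an integer $n_0\ge4/\kappa$. For $i=1,\dots,l$, let $j_i$ be given by Theorem~\ref{decrease} for $n=n_{i-1}$, and put $n_i=T_{j_i}$. Each $n_i$ divides $N=n_l$. For the $m$-th walk with $m=\max_ij_i$, we obtain
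\[\log|\mathcal A|\ge h_N(n_0)-h_N(n_l)=\sum_{i=1}^l\big(h_N(n_{i-1})-h_N(n_i)\big)\ge l\kappa,\]
a contradiction.
\end{proof}

\begin{cor}\label{fp}
There is a finitely presented group of finite asymptotic dimension that admits no regular map, and hence no coarse embedding, into any amenable group.
\end{cor}

\begin{proof}
Choose $\Gamma$ to be recursively presented. We use Higman's embedding theorem \cite{Higman} in the form given by its standard proof, see \cite[Chapter~12]{Rotman}. A finitely generated recursively presented group embeds in a finitely presented group, and the latter is obtained from the given group and finitely generated free groups by finitely many free products and HNN extensions. By Theorem~\ref{asdim}\ref{asdim3}, the resulting overgroup of $\Gamma$ has finite asymptotic dimension. A regular map defined on it restricts to a regular map on $\Gamma$, so Theorem~\ref{main} applies.
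\end{proof}

We end with a dynamical consequence. Property A is equivalent to the existence of an amenable action on a compact space \cite{HR}. For $\Gamma$, no such action owes its amenability to a cocycle with trivial kernel into an amenable group.

\begin{cor}
Let $\Gamma$ act on the right by homeomorphisms of a nonempty compact space $X$. If $c\colon X\times\Gamma\to A$ is a continuous cocycle into an amenable group, then $c(x,\gamma)=1$ for some $x\in X$ and $\gamma\ne1$.
\end{cor}

\begin{proof}
Fix $x\in X$ and put $f(\gamma)=c(x,\gamma)$. The cocycle identity reads $f(\gamma)^{-1}f(\gamma s)=c(x\gamma,s)$. By compactness, this takes finitely many values for each $s$. If the conclusion failed, $f$ would also be injective, contrary to Theorem~\ref{main}.
\end{proof}

\end{document}
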